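\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\fs}{\mathfrak s}

\begin{document}

\title{On the $\mu$-constant problem for surface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We settle the $\mu$-constant problem in dimension two, by showing that a deformation of any normal surface singularity is equisingular as soon as the cobordism between the special link and the general link has the homology of a product.
\end{abstract}
\maketitle
\tableofcontents

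\section{Introduction}

A long-standing question in singularity theory is the $\mu$-constant problem, left open by L\^e and Ramanujam \cite{LR} in 1976. The \textbf{Milnor number} of a germ $f:(\C^{n+1},0)\to(\C,0)$ with an isolated critical point is the codimension $\mu$ of its Jacobian ideal. The \textbf{embedded topological type} of $f$ is the homeomorphism type of the germ $(\C^{n+1},f^{-1}(0))$. L\^e and Ramanujam proved that, for $n\neq2$, a family with constant $\mu$ has constant embedded topological type. They apply the $h$-cobordism theorem to the region between two Milnor fibres. For $n=2$ this region is a four-dimensional cobordism, and their argument only shows that it has the homology of a product. The problem asks whether the conclusion holds in this dimension too.

The answer is known to be positive for families $f+tg$ \cite{Pa} and for Newton non-degenerate families \cite{LMS}. Perron and Shalen \cite{PeS} obtained a partial result through the topology of graph manifolds. For Gorenstein surfaces, Laufer \cite{La} showed that a family with constant link has a simultaneous resolution. Okuma \cite{Ok} obtained a simultaneous resolution, with control on part of the exceptional curve, when Wahl's characteristic number \cite{Wa2} is constant. Fern\'andez de Bobadilla and Pe\l ka \cite{FP} proved that $\mu$-constant families are equimultiple in every dimension.

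We work with arbitrary normal surface singularities. By a \textbf{family} we mean a flat morphism $\pi:\cX\to T$ from a complex algebraic variety to a smooth curve, together with a point $0\in T$ and a section $\sigma$, such that:
\begin{itemize}
\item the fibres of $\pi$ are normal surfaces; and
\item $\pi$ is smooth outside $\sigma(T)$.
\end{itemize}
We write $X_t$ for the germ of the fibre at $\sigma(t)$, $L_t$ for its link, and $o=\sigma(0)$. Choose a small ball $B$ around $o$, then $t\neq0$ very close to $0$, and then a much smaller ball $B'$ around $\sigma(t)$. Put
$$M=\pi^{-1}(t)\cap B,\qquad V=M\setminus\operatorname{int}B'.$$
The $4$-manifold $V$ has boundary $L_0\sqcup-L_t$, and we call it the \textbf{vanishing cobordism}. It is an integral (resp.\ rational) homology cobordism exactly when $M$ is acyclic over $\Z$ (resp.\ $\Q$).

The family is \textbf{equisingular} if, after a finite base change, over a small disc $D$ around $0$ there is a resolution $\widetilde\cX\to\cX$ with the following properties: it is an isomorphism outside $\sigma$, the manifold $\widetilde\cX$ is smooth over $D$, and the preimage of $\sigma$ has normal crossings relative to $D$. We count smooth points among the quotient singularities.

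\begin{thm}\label{t:main}
For a family of normal surface singularities the following are equivalent.
\begin{enumerate}
\item $V$ is an integral homology cobordism.
\item $V$ is diffeomorphic to $L_0\times[0,1]$.
\item The family is equisingular.
\end{enumerate}
If $X_t$ is not a quotient singularity, they also hold whenever $V$ is a rational homology cobordism.
\end{thm}

This gives the missing case of the theorem of L\^e and Ramanujam.

\begin{cor}\label{c:mu}
Let $f_t:(\C^3,0)\to(\C,0)$ be a holomorphic family of germs, over a connected base, with constant finite Milnor number. Then the Milnor open books of the $f_t$ are all diffeomorphic. In particular, the embedded topological type is constant.
\end{cor}

\begin{proof}
A germ with Milnor number $\mu$ is right equivalent to its $(\mu+1)$-jet. The jets with Milnor number $\mu$ form a locally closed algebraic set, and two points in one connected component of this set are joined by a chain of algebraic curves. Hence it suffices to prove local constancy for a family of polynomials over a smooth algebraic curve.

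Let $B$ be a Milnor ball for $f_0$. Since $\mu$ is constant, the origin is the only critical point of $f_t$ in $B$. Thus the surfaces $f_t=0$ form a family near $o$. Fix a small disc $\Delta_0\subset\C$ around $0$. For $t$ close to $0$, the set $B\cap f_t^{-1}(\Delta_0)$ is homeomorphic to $B\cap f_0^{-1}(\Delta_0)$, which is contractible. It is also homotopy equivalent to $M$, because $0$ is the only critical value. So $M$ is acyclic, and $V$ is a product by Theorem~\ref{t:main}.

For a concentric disc $\Delta\subset\Delta_0$, the boundary of $B\cap f_t^{-1}(\Delta)$ carries an open book. It does not depend on $\Delta$, and it is the Milnor open book of $f_0$. If $\Delta$ is very small, $B\cap f_t^{-1}(\Delta)$ is the union of $B'\cap f_t^{-1}(\Delta)$ and $V\times\Delta$, with $f_t$ the projection on the second piece. The boundary of the first piece is the Milnor open book of $f_t$. As $V$ is a collar, the two open books are diffeomorphic. The last assertion follows from the local cone structure.
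\end{proof}

Theorem~\ref{t:main} is a counterpart for surfaces of the equisingularity criterion of Buchweitz and Greuel for curves \cite{BG}. The restriction in its last sentence is needed, because some singularities have smoothings whose Milnor fibre is a rational homology ball \cite{Wa1}. Those singularities were recently shown to be weighted homogeneous \cite{BPSS,PS}. That result concerns the case in which $X_t$ is smooth, and we do not use it.

In the quotient case we adapt the method of Lisca \cite{Li} and Lecuona \cite{Le}. They glue a manifold without rational homology to a negative definite plumbing, and Donaldson's theorem \cite{Do} then constrains the lattice of the plumbing. Stipsicz, Szab\'o and Wahl \cite{SSW} used Donaldson's theorem in this way for Milnor fibres.

Suppose first that $X_t$ is a quotient singularity. We glue the plumbing of $X_0$ to $V$. If $L_t$ is a lens space, the result can be closed up with the complementary chain. If the graph of $X_t$ has three legs, its dual plumbing is indefinite, as in \cite{Le}. We therefore use the version of Donaldson's theorem for manifolds with boundary, due to Ozsv\'ath and Szab\'o \cite{OS1}. The resulting inequality between the two lattices is opposite to one that comes from the Riemann--Roch theorem. Equality must hold, and this reduces the problem to rational double points, where it is classical.

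For the other singularities we again exploit the absence of homology, but with a different inequality. We cut $V$ into pieces by means of a semistable minimal model, a technique of Koll\'ar and Shepherd-Barron \cite{KSB}. The regions where the pieces meet contribute nothing to the Euler characteristic. By the logarithmic Bogomolov--Miyaoka--Yau inequality no piece contributes a negative amount, and a piece of general type contributes a positive one. Since $\chi(V)=0$, there is no such piece.

Section~\ref{s:cases} collects the results we quote and states Theorems~\ref{t:quot} and \ref{t:non}, which treat the two cases. Section~\ref{s:prod} deduces Theorem~\ref{t:main} from them. Their proofs occupy Sections~\ref{s:div} to \ref{s:proofs}.

\section{The two cases}\label{s:cases}

We may shrink $T$ and make finite base changes, since neither affects $V$. We also write $t$ for a local parameter at $0$. The terms klt, plt, dlt and lc are those of \cite{KM}.

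\medskip
\noindent\textbf{Plumbings and Milnor fibres. }
The minimal resolution $\widetilde X$ of a rational singularity is a negative definite plumbing. Let $\Lambda=H_2(\widetilde X;\Z)$, let $n$ be its rank, and let $K\in\Lambda\otimes\Q$ be the canonical class. A subscript $0$ or $t$ indicates the singularity. We use the following results.

\begin{itemize}
\item[(A)] If $W$ is a negative definite smooth $4$-manifold bounded by a rational homology sphere $Y$, then $c_1(\fs)^2+b_2(W)\leq4d(Y,\fs|_Y)$ for every spin$^c$ structure $\fs$ \cite[Theorem 9.6]{OS1}. If $W$ is the minimal resolution of a quotient singularity, every spin$^c$ structure on $Y$ has an extension for which equality holds \cite[Corollary 1.5]{OS2}.
\item[(B)] For an almost complex $4$-manifold bounded by a rational homology sphere, $c_1^2-2\chi-3\operatorname{sign}$ depends only on the homotopy class of the complex tangencies of the boundary \cite{Go}.
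\item[(C)] The Milnor fibre of a smoothing of a normal surface singularity has the homotopy type of a $2$-complex and has $b_1=0$ \cite{GS}. Its intersection form satisfies $b_2^++b_2^0=2p_g$ \cite{St}.
\end{itemize}

\medskip
\noindent\textbf{Models. }
A \textbf{model} is a normal variety $\cY$ with a projective birational morphism to $\cX$ that is an isomorphism outside $\sigma(T)$. After shrinking $T$, each exceptional divisor either dominates $T$ or lies over $o$. We call it \textbf{horizontal} or \textbf{vertical} accordingly. On every model, $H$ denotes the reduced sum of the horizontal exceptional divisors, and $Y_0$ denotes the fibre over $0\in T$.

\begin{itemize}
\item[(D)] After a finite base change there is a $\Q$-factorial model $\cW$ such that $(\cW,H+W_0)$ is dlt and $K_\cW+H+W_0$ is semiample over $\cX$. This follows from semistable reduction \cite[Theorem 7.17]{KM}, the log minimal model program for threefolds \cite{FA}, and log abundance \cite{KMM} in its relative form \cite[Appendix]{Fu}.
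\item[(E)] Every lc pair has a crepant $\Q$-factorial dlt modification, which extracts only divisors of discrepancy $-1$ \cite[Theorem 3.1]{KK}.
\item[(F)] Let $(S,C)$ be an lc surface germ with $C$ reduced. Then $C$ is smooth or nodal, and it is smooth if the pair is plt. If $C=C_1+C_2$ with both summands Cartier and nonzero, then $S$ is smooth and $C_1,C_2$ are smooth and transverse \cite[Theorem 4.15]{KM}.
\item[(G)] Let $(S,C)$ be a projective dlt surface with $C$ reduced and $K_S+C$ semiample. Then $(K_S+C)^2\leq3\chi(S\setminus C)$. The inequality holds with the orbifold Euler number, which is at most the topological one; see \cite[Chapter 10]{FA} and \cite[Theorem 0.1]{Lan}.
\end{itemize}

We also use the standard properties of a $\Q$-factorial dlt pair with reduced boundary \cite[Chapter 4]{Ko}. The underlying variety is klt, hence Cohen--Macaulay. The boundary components are normal and inherit dlt pairs by adjunction. The lc centres are the components of the intersections of boundary components.

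A model is a \textbf{product model} if the preimage of $\sigma(T)$ is $H$ and, near each point over $o$, the pair $(\cY,H)$ is analytically isomorphic over $T$ to $\bigl((\C^2,C)/G\bigr)\times D$. Here $G$ is a finite diagonal group and $C$ consists of one or both coordinate axes.

\begin{thm}\label{t:quot}
Suppose that $X_t$ is a quotient singularity and that $V$ is an integral homology cobordism. Then the germ of $(\cX,\sigma)$ at $o$ is isomorphic over $T$ to $(X_0,o)\times D$.
\end{thm}

\begin{thm}\label{t:non}
Suppose that $X_t$ is not a quotient singularity and that $V$ is a rational homology cobordism. Then, after a finite base change, the family has a product model.
\end{thm}

Both proofs begin with the observation that $\cX\setminus\sigma$ has locally the homology of $L_0$ (Section~\ref{s:div}). For Theorem~\ref{t:quot} we then show that the canonical covers of the fibres form a flat family (Section~\ref{s:plumb}). For Theorem~\ref{t:non} we compute $\chi(V)$ on two different models (Section~\ref{s:euler}). The first computation removes the vertical divisors, and the second shows that what remains is locally a product.

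\section{Existence of product structures}\label{s:prod}

\begin{lem}\label{l:res}
A family with a product model is equisingular.
\end{lem}

\begin{proof}
Near the fibre over $o$, the singular locus of the model consists of finitely many disjoint sections. Along each of them the pair is the product of a toric surface pair with $D$. Replace each toric factor by its minimal resolution. This changes nothing outside these sections, and the total transform of $H$ has normal crossings relative to $D$.
\end{proof}

\begin{lem}\label{l:collar}
If a family is equisingular, then $V$ is a product.
\end{lem}

\begin{proof}
Let $E\subset\widetilde\cX$ be the reduced preimage of $\sigma$. Let $\rho$ be the squared norm of the canonical section of $\cO(E)$ for a real analytic metric. In coordinates over $D$, the function $\rho$ is a positive function times $|x|^2$ or $|xy|^2$. So there is $\eta>0$, independent of $t$, such that $\{\rho\leq\eta\}$ lies over the interior of $B$ and $\rho$ has no fibrewise critical points in $\{0<\rho\leq\eta\}$.

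The hypersurface $\rho=\eta$ divides $V$ into two parts. The inner part is a product, by the uniqueness of the neighbourhoods of an analytic set defined by real analytic functions \cite{Du}, applied to the fibre over $t$. By Ehresmann's theorem, the outer part is diffeomorphic to the corresponding region of the fibre over $0$. That region is a product for the same reason.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Lemma~\ref{l:collar} shows that (3) implies (2), and (2) clearly implies (1). If $X_t$ is a quotient singularity, (1) implies (3) by Theorem~\ref{t:quot}: take the product of a good resolution of $X_0$ with $D$. Otherwise, Theorem~\ref{t:non} and Lemma~\ref{l:res} give (3) as soon as $V$ is a rational homology cobordism.
\end{proof}

\section{Divisors on the total space}\label{s:div}

For a small disc $D$, put $U=(B\cap\pi^{-1}(D))\setminus\sigma(D)$. This is a manifold with boundary $\partial U\cong L_0\times D$, and $\pi:U\to D$ is a submersion.

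\begin{lem}\label{l:U}
Let $R$ be $\Z$ or $\Q$. If $V$ is an $R$-homology cobordism, then the inclusion $L_0\subset U$ is an $R$-homology equivalence.
\end{lem}

\begin{proof}
Let $U_0$ be the fibre over $0$ and let $U^*=U\setminus U_0$. The pair $(U^*,\partial U^*)$ fibres over the punctured disc, with fibre homotopy equivalent to $(V,L_0)$. Hence $H^*(U^*,\partial U^*;R)=0$. Moreover $U_0\cong L_0\times(0,1]$, so $H^*(U_0,L_0;R)=0$. The Gysin sequence
$$H^{k-2}(U_0,L_0;R)\longrightarrow H^k(U,\partial U;R)\longrightarrow H^k(U^*,\partial U^*;R)$$
now gives $H^*(U,\partial U;R)=0$.
\end{proof}

\begin{lem}\label{l:pure}
Suppose that $V$ is a rational homology cobordism, and let $\cY$ be a $\Q$-factorial model with $H\neq0$. Then the fibre of $\cY\to\cX$ over $o$ is contained in the union of the exceptional divisors.
\end{lem}

\begin{proof}
Let $A$ be a relatively ample divisor on $\cY$. Choose a resolution $g:\cZ\to\cY$, an isomorphism outside $\sigma$, on which the preimage of $\sigma$ is a simple normal crossing divisor.

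The restriction of $c_1(A)$ to $L_0$ extends over a resolution of $X_0$. That resolution has a nondegenerate intersection form, so the restriction is torsion. By Lemma~\ref{l:U}, $c_1(A)$ vanishes in $H^2(U;\Q)$. Therefore, over $B\cap\pi^{-1}(D)$, we have $c_1(g^*A)=-[G']$ for a $\Q$-divisor $G'$ supported over $\sigma$.

The horizontal coefficients of $G'$ are determined by intersection numbers on a general fibre. So different local branches of one algebraic divisor have the same coefficient, and $G'$ is algebraic. Put $G=g_*G'$. The divisor $G'-g^*G$ is $g$-exceptional and numerically trivial for $g$, so it vanishes by the negativity lemma \cite[Lemma 3.39]{KM}.

It follows that $G\cdot C=-A\cdot C<0$ for every curve $C\subset\cY$ over $o$. Thus $C$ lies in the support of $G$, which is exceptional. The fibre over $o$ is connected, and it has positive dimension because $H\neq0$. Hence it is covered by such curves.
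\end{proof}

\section{Plumbings and canonical covers}\label{s:plumb}

In this section $X_t$ is a quotient singularity. The first lemma holds for analytic families as well, and we shall also apply it to one.

\begin{lem}\label{l:rat}
If $\chi(V)=0$, then $X_0$ is rational and has a smoothing with Milnor number $n_t$.
\end{lem}

\begin{proof}
The singularity $X_t$ has a smoothing whose Milnor fibre is diffeomorphic to $\widetilde X_t$ \cite{Ar}. By openness of versality \cite[Section II.1]{GLS}, $X_0$ has a smoothing with Milnor fibre $F=V\cup\widetilde X_t$. We have $\chi(F)=1+n_t$, so $b_2(F)=n_t$ by (C). Hence $H_2(F;\Q)$ is spanned by $\Lambda_t$ and is negative definite. By (C) again, $p_g(X_0)=0$.
\end{proof}

For the rest of the section we assume that $V$ is an integral homology cobordism. In particular $X_0$ is rational. Recall that the \textbf{index} of a singularity is the least positive multiple of its canonical divisor that is Cartier.

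\begin{lem}\label{l:index}
The singularities $X_0$ and $X_t$ have the same index $m$, and $mK_\cX$ is Cartier at $o$.
\end{lem}

\begin{proof}
By Lemma~\ref{l:U}, the inclusions of $L_0$, $V$ and $L_t$ in $U$ are homology equivalences. Let $m$ be the order of $c_1(K_U)$ in the finite group $H^2(U;\Z)$. It is also the order of the canonical class on each of the two links.

By \cite{El}, $\cX$ has rational singularities near $o$. On a resolution $\cZ$ of a small Stein neighbourhood of $o$ we thus have $H^1(\cO)=H^2(\cO)=0$, so line bundles are determined by their Chern classes. The class of $mK_\cZ$ vanishes on $U$, so it is an integral combination of exceptional divisors. Hence $mK_\cZ$ is linearly equivalent to an exceptional divisor, and $mK_\cX$ is trivial. The same argument on $X_0$ and on $X_t$ shows that each has index $m$.
\end{proof}

For a rational singularity $X$ and $i\in\Z$, define
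$$\gamma_i(X)=\frac18\max\bigl\{\kappa^2-K^2\ :\ \kappa\in(1-2i)K+2\Lambda\bigr\}.$$
This is a periodic function of $i$, because a multiple of $K$ lies in $\Lambda$. Let $\fs_i$ be the spin$^c$ structure of the complex structure, twisted by the $i$-th power of the canonical bundle. The classes $-\kappa$ in the definition are the Chern classes of the spin$^c$ structures on $\widetilde X$ that agree with $\fs_i$ on the link.

\begin{prop}\label{p:lattice}
We have $\gamma_i(X_0)\leq\gamma_i(X_t)$ for every $i$.
\end{prop}

\begin{proof}
The manifold $W=\widetilde X_0\cup_{L_0}(-V)$ is negative definite, with $b_2(W)=n_0$ and boundary $L_t$. Since $V$ is complex, $\fs_i$ is defined on all of $V$, where its Chern class is torsion. Glue it to a structure on $\widetilde X_0$ that realizes the maximum defining $\gamma_i(X_0)$. The two parts of (A) give
$$8\gamma_i(X_0)+K_0^2+n_0\ \leq\ 4d(L_t,\fs_i)\ =\ 8\gamma_i(X_t)+K_t^2+n_t.$$
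The complex manifolds $\widetilde X_0$ and $\widetilde X_t\cup V$ induce homotopic plane fields on $L_0$. Their invariants in (B) are $K_0^2+n_0-2$ and $K_t^2+n_t-2$. These are equal, and the claim follows.
\end{proof}

The same numbers appear in the Riemann--Roch theorem. For the relation between correction terms and Riemann--Roch on rational singularities, see N\'emethi \cite{Ne}. We write $\omega^{[i]}$ for the reflexive powers of the dualizing sheaf.

\begin{lem}\label{l:RR}
Let $S$ be a projective scheme of pure dimension two, which is Gorenstein outside one point, and whose germ at that point is a rational singularity $X$. Then $\chi(S,\omega_S^{[i]})-\gamma_i(X)$ is a polynomial in $i$. Moreover $\gamma_0(X)=0$.
\end{lem}

\begin{proof}
Let $\nu:\widetilde S\to S$ be the minimal resolution of that point. For $Z\in\Lambda$ put $\cL_Z=\omega_{\widetilde S}^i(-Z)$ and $\kappa=(1-2i)K+2Z$. Riemann--Roch on the exceptional curves gives
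$$\chi(\cL_Z)=\chi(\omega_{\widetilde S}^i)+\tfrac18\bigl(\kappa^2-(1-2i)^2K^2\bigr).$$
The sheaf $\nu_*\cL_Z$ has finite colength in $\omega_S^{[i]}$, and $R^1\nu_*\cL_Z$ has finite length. Hence $\chi(\cL_Z)\leq\chi(\omega_S^{[i]})$.

Equality holds for some $Z$. Indeed, $\nu^*\omega_S^{[i]}$ modulo torsion is a line bundle with direct image $\omega_S^{[i]}$ and no higher direct image \cite[Lemma 1.1]{AV}. Taking the maximum over $Z$, we obtain
$$\chi(\omega_S^{[i]})=\chi(\omega_{\widetilde S}^i)+\tfrac18\bigl(1-(1-2i)^2\bigr)K^2+\gamma_i(X).$$
The first two terms on the right are polynomials in $i$. For $i=0$ the formula reads $\gamma_0(X)=\chi(\cO_S)-\chi(\cO_{\widetilde S})$, which is zero by rationality.
\end{proof}

For rational homology ball smoothings, the next statement should be compared with the results of Park and Shin \cite{PS} on reflexive powers of the canonical sheaf.

\begin{prop}\label{p:flat}
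For every $i$, the restriction of $\omega_\cX^{[i]}$ to $X_0$ is $\omega_{X_0}^{[i]}$.
\end{prop}

\begin{proof}
The sheaf $\omega_\cX^{[i]}$ is reflexive. So it is flat over $T$, and its restriction to $X_0$ is a subsheaf of $\omega_{X_0}^{[i]}$ of finite colength $\delta_i\geq0$. Its restriction to a general fibre is reflexive. By Lemma~\ref{l:index}, $\delta_i$ is periodic in $i$, and $\delta_0=0$.

Replace $\cX$ by an affine neighbourhood of $o$, and compactify it to a projective family over $T$ whose total space is smooth outside $\sigma$. Let $S_0$ and $S_t$ be the special and the general fibre. They are Gorenstein outside $\sigma$, and flatness gives
$$\chi(S_t,\omega_{S_t}^{[i]})=\chi(S_0,\omega_{S_0}^{[i]})-\delta_i.$$
By Lemma~\ref{l:RR}, the function $\gamma_i(X_0)-\gamma_i(X_t)-\delta_i$ is a polynomial in $i$. It is also periodic, and it vanishes at $i=0$. Hence it is zero. Proposition~\ref{p:lattice} now gives $\delta_i\leq0$, so $\delta_i=0$.
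\end{proof}

\section{Euler characteristics of models}\label{s:euler}

Let $\cY$ be a model. For $q\in Y_0$, let $F_q$ be the Milnor fibre of the function $t$ at $q$, and put
$$\psi(q)=\chi(F_q\setminus H).$$
This is a constructible function. For $t\neq0$, the complement of $H$ in the fibre of $\cY$ is the complement of $\sigma(t)$ in the fibre of $\cX$. Nearby cycles commute with proper direct images \cite[Section 4.2]{Di}, so
\begin{equation}\label{e:chi}
\chi(V)=\int_\Phi\psi\,d\chi,
\end{equation}
where $\Phi$ is the fibre of $\cY\to\cX$ over $o$. We compute $\psi$ on local covers.

\begin{lem}\label{l:local}
Let $(\cY,q)$ be a klt threefold germ. Let $\Delta=\Delta_1+\dots+\Delta_s$, with $s\geq2$, be a reduced divisor such that $(\cY,\Delta)$ is lc and every $\Delta_j$ is $\Q$-Cartier and contains $q$. Assume that $\Delta_1$ is normal and Cartier away from the other $\Delta_j$.

Let $\cY'\to\cY$ be the abelian cover given by the subgroup of the local class group that the $\Delta_j$ generate, and let $x_j=0$ define the preimage of $\Delta_j$. Then one of the following holds.
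\begin{enumerate}
\item $\cY'$ is smooth, and $x_1,\dots,x_s$ are part of a coordinate system.
\item $s=2$, and $\cY'$ is the hypersurface $uv=h(x_1,x_2)$ in $\C^4$, where $h(0,0)=0$ and $x_1$ does not divide $h$.
\end{enumerate}
If $(\cY,\Delta)$ is dlt and the $\Delta_j$ are its boundary components, then (1) holds.
\end{lem}

\begin{proof}
The cover has a single point over $q$, and it is \'etale wherever all the $\Delta_j$ are Cartier. By \cite[Proposition 5.20]{KM}, $\cY'$ is klt and the pair $(\cY',\{x_1\cdots x_s=0\})$ is lc.

The surface $S=\{x_1=0\}$ is Cohen--Macaulay, and it is normal away from the other divisors. Applying (F) to transverse slices, we see that it is smooth at the generic points of its intersections with them. Hence $S$ is normal. By adjunction, $(S,\{x_2\cdots x_s=0\})$ is lc. If $s\geq3$, then (F) gives $s=3$ and conclusion (1).

Let $s=2$. By (F), the curve $C=\{x_1=x_2=0\}$ is smooth or nodal. The map $(x_1,x_2):\cY'\to\C^2$ is flat with fibre $C$, since $\cY'$ is Cohen--Macaulay. If $C$ is smooth we get (1). If $C$ is nodal, the map is induced from the versal deformation of the node, which gives the equation in (2). There $x_1\nmid h$, because $S$ is normal.

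In the dlt case with $s=2$, the pair induced on $\Delta_1$ is plt at $q$. Its crepant cover $(S,C)$ is then plt as well, so $C$ is smooth.
\end{proof}

\begin{lem}\label{l:dlt}
Let $\cW$ be a $\Q$-factorial model with $(\cW,H+W_0)$ dlt, and let $q\in W_0$. If $q$ lies on at least two components of $H+W_0$, then $\psi(q)=0$. Otherwise $\psi(q)\geq1$, with equality if $W_0$ is smooth at $q$.
\end{lem}

\begin{proof}
In the first case, apply Lemma~\ref{l:local} to the components through $q$, taking for $\Delta_1$ a component of $W_0$. We are in case (1). The cover is unbranched over $F_q\setminus H$. The preimage of this set is
$$\{x_1\cdots x_a=\varepsilon,\ \ x_{a+1}\cdots x_s\neq0\},$$
where $a$ is the number of components of $W_0$ through $q$. It has the homotopy type of a torus of dimension $s-1\geq1$, so $\psi(q)=0$.

In the second case $q\notin H$, and $F_q$ is the Milnor fibre of a smoothing of a normal surface germ. By (C), $\chi(F_q)\geq1$. If $W_0$ is smooth at $q$, then $F_q$ is a ball.
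\end{proof}

\begin{lem}\label{l:irr}
Let $\cY$ be a $\Q$-factorial model in which the preimage of $\sigma(T)$ is $H$. Suppose that $(\cY,H)$ is dlt and that $(\cY,H+Y_0)$ is lc. Then $\psi\geq0$ on $H\cap Y_0$, and $\psi$ vanishes there outside a finite set. Near each point of $H\cap Y_0$ where $\psi=0$, the pair $(\cY,H)$ has the form required of a product model.
\end{lem}

\begin{proof}
Let $q\in H\cap Y_0$. Apply Lemma~\ref{l:local} with $\Delta_1=Y_0$ and $x_1=t$, the other $\Delta_j$ being the components of $H$ through $q$. This is allowed because $Y_0\setminus H$ is smooth.

Suppose that (1) holds. The covering group fixes $t$ and acts on the other $x_j$ by characters. Completing them to a coordinate system of eigenfunctions gives the required product form. As in Lemma~\ref{l:dlt}, $\psi(q)=0$.

Suppose that (2) holds, so that the cover is $uv=h(t,x)$ and the preimage of $H$ is $\{x=0\}$. The preimage of $F_q\setminus H$ maps to the punctured disc $\{t=\varepsilon,\ x\neq0\}$. Its fibres are annuli, except over the zeros of $h$, where they are two discs meeting at a point. If $r$ is the degree of the cover, we get
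$$r\,\psi(q)=\#\{x\neq0\text{ near }0\ :\ h(\varepsilon,x)=0\}.$$

We claim that this number is positive. If it were zero, every branch of $h=0$ would be a coordinate axis. Since $t\nmid h$, the function $h$ would be a unit times $x^a$ with $a\geq1$. The curve $u=v=x=0$ would then be an lc centre of $(\cY',\{x=0\})$, because a transverse slice is the toric surface $uv=x^a$ with its full boundary. Its image would be a one-dimensional lc centre of $(\cY,H)$ lying on only one component of $H$. This is impossible for a dlt pair, and the claim follows.

Finally, in case (2) the map $(t,x)$ is a submersion at all the other points of $\{t=x=0\}$. So $\psi$ vanishes on a punctured neighbourhood of $q$ in $H\cap Y_0$. As $H\cap Y_0$ is compact, case (2) occurs at finitely many points.
\end{proof}

\section{Proof of Theorems~\ref{t:quot} and \ref{t:non}}\label{s:proofs}

\begin{proof}[Proof of Theorem~\ref{t:quot}]
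Let $m$ be as in Lemma~\ref{l:index}, and let
$$\cX'=\operatorname{Spec}\bigoplus_{i=0}^{m-1}\omega_\cX^{[i]}\longrightarrow\cX$$
be the canonical cover of the germ at $o$. It is \'etale outside $\sigma$. By Proposition~\ref{p:flat}, its central fibre is the canonical cover $X_0'$ of $X_0$, which is normal and Gorenstein.

Since $X_t$ also has index $m$, there is exactly one point over $\sigma(t)$. The germ $X_t'$ at that point is the canonical cover of a quotient singularity, so it is smooth or a rational double point. Thus $\cX'$ is an analytic family. Its vanishing cobordism is an $m$-fold cover of $V$, and so has Euler characteristic zero.

By Lemma~\ref{l:rat}, $X_0'$ is rational. Being Gorenstein, it is smooth or a rational double point. The same lemma shows that it has the same Milnor number as $X_t'$. In the miniversal deformation of a rational double point, all singularities of the non-central fibres have smaller Milnor number. Therefore $\cX'\cong X_0'\times D$ over $D$, compatibly with the sections.

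It follows that the universal cover of $\cX\setminus\sigma$ is finite, and that it is the germ of $(\C^2\setminus0)\times D$. The covering group $G$ acts on the germ of $\C^2\times D$, preserving $t$ and fixing $0\times D$. By averaging, we linearize this action along $0\times D$. A holomorphic family of representations of a finite group is locally trivial. Hence $\cX\cong(\C^2/G)\times D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:non}]
We first observe that $H\neq0$ on every model for which $(\cY,H)$ is dlt. Otherwise the general fibre would be unchanged and klt, and $X_t$ would be a quotient singularity. So Lemma~\ref{l:pure} applies to both of the dlt models below.

Let $\cW$ be given by (D), and let $W_1,\dots,W_k$ be its vertical exceptional divisors. Let $C_i$ be the intersection of $W_i$ with the other components of $H+W_0$. The pair $(W_i,C_i)$ is a projective dlt surface, and
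$$(K_\cW+H+W_0)|_{W_i}=K_{W_i}+C_i.$$
The different has no further terms, because $W_i$ is Cartier away from $C_i$. This divisor is semiample, since $W_i$ lies over $o$.

By Lemma~\ref{l:pure}, a point over $o$ that lies on only one component of $H+W_0$ belongs to some $W_i\setminus C_i$. Formula \eqref{e:chi}, Lemma~\ref{l:dlt} and (G) give
$$0=\chi(V)=\sum_{i=1}^k\int_{W_i\setminus C_i}\psi\,d\chi\ \geq\ \sum_{i=1}^k\chi(W_i\setminus C_i)\ \geq\ \frac13\sum_{i=1}^k(K_{W_i}+C_i)^2.$$
Every term of the last sum is nonnegative, so every term is zero. Hence the morphism $\cW\to\cW^c$ over $\cX$ defined by $K_\cW+H+W_0$ contracts all the $W_i$. The model $\cW^c$ thus has no vertical exceptional divisor, and $(\cW^c,H+W_0^c)$ is lc.

Apply (E) to the pair $(\cW^c,H)$, and call the result $\cY$. An extracted divisor has discrepancy $-1$ for this pair. Its centre cannot lie in the Cartier divisor $W_0^c$, since the pair remains lc when $W_0^c$ is added. After shrinking $T$, all the extracted divisors are therefore horizontal. So $\cY$ is a $\Q$-factorial model with no vertical exceptional divisor, $(\cY,H)$ is dlt, and $(\cY,H+Y_0)$ is lc.

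By Lemma~\ref{l:pure}, the fibre of $\cY$ over $o$ is $H\cap Y_0$. After shrinking $T$ once more, the preimage of $\sigma(T)$ is $H$. Formula \eqref{e:chi} and Lemma~\ref{l:irr} now express $\chi(V)=0$ as a finite sum of nonnegative values of $\psi$. Thus $\psi$ vanishes on all of $H\cap Y_0$, and by Lemma~\ref{l:irr} the model $\cY$ is a product model.
\end{proof}

\end{document}
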